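\documentclass{amsart}
\usepackage[colorlinks]{hyperref}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Zp}{\mathbb{Z}[\tfrac1p]}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\title[Finiteness via the Brauer homomorphism]{Finiteness for Hecke algebras of
$p$-adic groups via the Brauer homomorphism}
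\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dat, Helm, Kurinczuk and Moss showed that the Hecke algebras of a reductive
$p$-adic group over a noetherian $\ZZ_\ell$-algebra, $\ell\neq p$, are finite over
their centers, and that the centers are of finite type. Their argument rests on the
Fargues--Scholze construction and on the geometry of moduli spaces of Langlands
parameters. We give a proof that uses neither, and that works directly over
$\ZZ[1/p]$. The main step is to show that the constant term of a rank one
Harish-Chandra $j$-function is an $\ell$-adic unit. We obtain this from two
applications of the Brauer homomorphism and a tame twist.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

Let $F$ be a non-archimedean local field whose residue field has $q$ elements and
characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive
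group. For a commutative ring $R$ and a compact open subgroup $H$ of $G$, we write
$R[H\backslash G/H]$ for the Hecke algebra. This paper gives a new proof of the
following theorem.

\begin{theorem}\label{thm:main}
Let $R$ be a noetherian $\Zp$-algebra. The center of $R[H\backslash G/H]$ is an
$R$-algebra of finite type, and $R[H\backslash G/H]$ is a finite module over it.
\end{theorem}

For representations, it takes the following form.

\begin{corollary}\label{cor:main}
Let $R$ be as above and let $V$ be a finitely generated smooth $RG$-module. Let
$\mathfrak Z_V\subset\End_{RG}(V)$ be the image of the center of the category of
smooth $RG$-modules. Then $\mathfrak Z_V$ is an $R$-algebra of finite type, and
$V^H$ is a finite $\mathfrak Z_V$-module for every $H$.
\end{corollary}

For $R=\CC$ both statements are due to Bernstein \cite{BD}. For noetherian
$\ZZ_\ell$-algebras with $\ell\ne p$ they are Theorems 1.1 and 1.2 of Dat, Helm,
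Kurinczuk and Moss \cite{DHKM}, who extended them to $\Zp$-algebras in
\cite{DHKM2}. Their proof takes its central elements from the excursion operators of
Fargues and Scholze \cite{FS}. It then shows that there are enough of them by
proving a finiteness theorem for coarse moduli spaces of Langlands parameters.
Cotner \cite{Cot} has since obtained this second part from a general theorem on
character varieties, but as far as we know every proof for general $G$ has relied on
\cite{FS}. Earlier, Dat \cite{Dat09} had proved noetherianity by type theory for
several families of groups, without finiteness over the center.

The proof below involves no Langlands parameters, no sheaves and no types. Besides
the structure theory of $G$, it uses Bernstein's theory over $\CC$ and the existence
of cocompact lattices \cite{BH}. Fields of characteristic $p$ are reduced to fields
of characteristic zero by the comparison of Hecke algebras over close fields
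\cite{Gan}. The key statement is an integral form of Bernstein's stabilization
theorem.

\begin{theorem}\label{thm:stab}
Suppose that $F$ has characteristic zero. Let $P=MU$ be a parabolic subgroup, $K$ a
Moy--Prasad subgroup adapted to $M$, and $T\in\Zp[K\backslash G/K]$ the Hecke
operator of the central element of $M$ contracting $U$ that is defined in
\S\ref{sec:hecke}. There are $S\in\Zp[K\backslash G/K]$ and $d\geq1$ such that
\begin{equation}\label{eq:drazin}
ST=TS,\qquad TS^2=S,\qquad T^{d+1}S=T^d .
\end{equation}
\end{theorem}

In \cite[\S4]{DHKM}, stabilization is a consequence of finiteness and of further
properties of the excursion operators. Here it is proved first, and finiteness
follows from it.

\medskip

The strategy is as follows. By letting $T$ act on functions on compact quotients
$\Gamma\backslash G$, we reduce Theorem \ref{thm:stab} to a statement in corank one:
a representation induced from a cuspidal representation $\sigma$ of a maximal Levi
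subgroup can only be reducible at points that are $\ell$-adic units. The
reducibility points are controlled by the zeros of a polynomial $c$ with
$\ell$-integral coefficients, the numerator of Harish-Chandra's $j$-function. So we
must show that $c(0)$ is a unit. This takes three observations.
\begin{enumerate}
\item If $\ell$ is a large prime factor of $q-1$, then $M$ is the centralizer of an
element of order $\ell$. The Brauer homomorphism from $G$ to $M$ gives
$c(0)\equiv1$.
\item Suppose that $q-1$ has some large prime factor $\ell'$. The first case, for
$\ell'$, shows that $c(0)$ does not change when $\sigma$ is twisted by a character
of order $\ell'$. After a suitable twist there is no reducibility at all, and this
settles every $\ell$.
\item The Brauer homomorphism for the unramified extension of degree $\ell$ allows
us to replace $q$ by $q^\ell$. After finitely many replacements we are in the second
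case.
\end{enumerate}

To deduce Theorem \ref{thm:main}, we write down elements of the complex Bernstein
center. We take a Weyl-invariant element of the group ring of the cocharacter
lattice and evaluate it on the central character of the cuspidal support. Theorem
\ref{thm:stab} and an induction on the rank show that these elements are integral
away from finitely many double cosets, where they have bounded denominators. Passing
to a sublattice removes the denominators, and the Cartan decomposition finishes the
proof.

\medskip

Several of the tools come from earlier work. Dat \cite{Dat05} related
$\ell$-integrality to the reducibility points in corank one, and used cocompact
lattices to study it. Step~1 in \S\ref{sec:steps} follows those ideas. The Brauer
homomorphism for Hecke algebras is due to Treumann and Venkatesh \cite{TV}, and Feng
\cite{Feng} applied it to cyclic base change of Bernstein centers. Proposition
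\ref{prop:c} is an algebraic version of the relation between the Plancherel density
and the $j$-function \cite{Wal,Hei}. Moss and Trias \cite{MT} study integral
$j$-functions in the opposite direction, starting from Theorem \ref{thm:main}. Lemma
\ref{lem:selberg} is a form of the Selberg principle (compare \cite{BB}), and the
use of the Cartan decomposition is Bernstein's.

Section \ref{sec:complex} collects what we need over $\CC$. Theorem \ref{thm:stab}
is proved in Section \ref{sec:integral}, and Theorem \ref{thm:main} in Section
\ref{sec:center}.

\section{Stabilization on the complex side}\label{sec:complex}

Until \S\ref{sec:end}, the field $F$ has characteristic zero and representations are
smooth and complex. We fix a uniformizer $\varpi$. The functors $i_P$ and $r_P$ are
normalized, $\omega_\sigma$ is the central character of $\sigma$, and $A_M$ is the
split center of $M$. For each prime $\ell\neq p$ we extend the $\ell$-adic absolute
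value to an absolute value $|\cdot|$ on $\CC$. Its valuation ring is $\OO$, its
residue field is $k$, and ``unit'' means unit of $\OO$.

Haar measures are chosen so that open pro-$p$ subgroups have volume in $p^{\ZZ}$.
For such a subgroup $K$, let $\HH(G,K)$ be the convolution algebra of compactly
supported $K$-biinvariant complex functions, with unit $e_K$ and trace
$\tau(y)=y(1)$. For a $\Zp$-algebra $\Lambda$, let
$\HH_\Lambda(G,K)\simeq\Lambda[K\backslash G/K]$ be the algebra of $\Lambda$-valued
functions.

We use the following standard facts \cite{BD,Ren}. The irreducible representations
separate the elements of $\HH(G,K)$. The Bernstein center of $G$ is the ring of
regular functions on the variety of cuspidal supports. An element of it acts on
$r_PV$ through its pullback to the corresponding variety for the Levi factor of $P$.

\subsection{Hecke operators}\label{sec:hecke}
Let $P=MU$ and $\bar P=M\bar U$ be opposite parabolic subgroups. For $m\in M$, let
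$\deg m$ be the valuation of $\det(\Ad(m)|\Lie U)$, so that $\delta_P=q^{-\deg}$.
Let $\lambda_P$ be the sum of the coroots of the absolute roots in $U$. It is a
cocharacter of $A_M$ with image in the derived group, and
$\lambda_{\bar P}=-\lambda_P$. Its weights on $\Lie U$ are positive, and their sum
is at most $3(\dim G)^2$. We put
\[a=a_P=\lambda_P(\varpi)^2 .\]

We call $K$ \emph{adapted} to $M$ if it is a Moy--Prasad group $G_{x,r}$ \cite{MP},
with $r>0$ and $x$ in the extended building of $M$. For fixed $x$ these groups are
pro-$p$, are normal in the stabilizer of $x$, and form a basis of neighborhoods
of $1$. We have $K=K^+K_MK^-$, where the factors are the intersections of $K$ with
$U$, $M$ and $\bar U$. When $K$ is fixed, we give $K$ and $K_M$ volume $1$. Put
\[M^+=\{m\in M: mK^+m^{-1}\subset K^+,\ m^{-1}K^-m\subset K^-\}.\]
If $m$ moves $x$ by a translation along $A_M$, then $m$ normalizes $K_M$. If
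moreover the eigenvalues of $\Ad(m)$ on $\Lie U$ have nonnegative valuation, then
$m\in M^+$. Every compact subset of $M$ is carried into $M^+$ by a power of $a$.

For $h\in\HH(M,K_M)$ supported in $M^+$, set
\[t(h)=e_K\,(\delta_P^{-1/2}h)\,e_K\in\HH(G,K),\]
and abbreviate $t(me_{K_M})$ to $t(m)$. The map $t$ is multiplicative, and the
projection $V^K\to(r_PV)^{K_M}$ intertwines $t(h)$ with $h$ for every
representation $V$ (see \cite[\S\S6--7]{BK}). Since $KmK=K^+K_MmK_MK^-$ for
$m\in M^+$, distinct double cosets in $M^+$ give distinct double cosets in $G$. In
particular $t(h)$ is $\OO$-valued if and only if $h$ is. Define
\[T=t(a)=\delta_P(a)^{-1/2}e_Kae_K,\qquad T^*=\delta_P(a)^{-1/2}e_Ka^{-1}e_K .\]
Both are $\Zp$-valued, and $T^*$ is the analogue of $T$ for $\bar P$. From
$[Ka^nK:K]=\delta_P(a)^{-n}$ we get
\begin{equation}\label{eq:orth}
\tau\bigl(t(h)\,T^{*n}\bigr)=h(a^n)\qquad(n\ge0).
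\end{equation}

In any ring, an element $S$ satisfying \eqref{eq:drazin} for some $d$ is called a
\emph{Drazin inverse} of $T$. It is unique, it commutes with everything that
commutes with $T$, and $\epsilon=ST$ is an idempotent. The stabilization theorem
\cite{Be,Bu}, \cite[VI.9]{Ren}, whose first assertion is the case
$V=C_c^\infty(G/K)$, reads as follows.

\begin{theorem}[Bernstein]\label{thm:bern}
The element $T$ has a Drazin inverse $S$ in $\HH(G,K)$. For every representation
$V$, the projection $V^K\to(r_PV)^{K_M}$ kills $(1-\epsilon)V^K$ and restricts to a
bijection on $\epsilon V^K$.
\end{theorem}

By uniqueness $S$ is fixed by $\operatorname{Aut}(\CC)$, so it is $\QQ$-valued.
Theorem \ref{thm:stab} therefore says that $S$ is $\ZZ_{(\ell)}$-valued for each
$\ell\neq p$.

For $h\in\HH(M,K_M)$ we put
\begin{equation}\label{eq:iota}
\iota(h)=S^n\,t(a^nh)\quad(n\gg0),\qquad \mu(h)=\tau(\iota(h)).
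\end{equation}
The map $\iota$ is multiplicative, and $\iota(a^nh)=t(a^nh)$ for $n\gg0$. The
operator $\iota(h)$ kills $(1-\epsilon)V^K$ and acts as $h$ on
$\epsilon V^K\simeq(r_PV)^{K_M}$. If $T$ has a Drazin inverse in $\HH_k(G,K)$, the
same formulas define maps $\iota_k$ and $\mu_k$ on $\HH_k(M,K_M)$.

\subsection{Cocompact lattices}
By Borel and Harder \cite{BH}, $G$ has a discrete cocompact subgroup $\Gamma_0$. It
is finitely generated and linear, hence residually finite. The elements of
$\Gamma_0$ that are $G$-conjugate into a given compact set form finitely many
$\Gamma_0$-conjugacy classes. So there is a normal subgroup $\Gamma$ of finite index
in which no element other than $1$ is conjugate into that set. This is what we mean
by taking $\Gamma$ \emph{small enough}.

The representation $\VV_\Gamma=C^\infty(\Gamma\backslash G)$ is admissible and
unitary, hence semisimple. An element $y\in\HH(G,K)$ acts on it through the kernel
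$\sum_{\gamma\in\Gamma} y(g^{-1}\gamma g')$. Thus, for $\Gamma$ small enough,
\begin{equation}\label{eq:lattice}
\tr(y|\VV_\Gamma)=\vol(\Gamma\backslash G)\,\tau(y),\quad
\text{and every nonzero value of $y$ is a value of $y\cdot1_{\Gamma K}$.}
\end{equation}
In particular
\begin{equation}\label{eq:mu}
\mu(h)=\vol(\Gamma\backslash G)^{-1}\tr(h\,|\,r_P\VV_\Gamma)
\qquad\text{for $\Gamma$ small enough.}
\end{equation}
So, for fixed Haar measures, $\mu$ does not depend on $K$ and is a
conjugation-invariant distribution on $M$.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item Let $\pi\subset\VV_\Gamma$ be irreducible and let $\rho$ be an irreducible
subquotient of $r_P\pi$. Then $|\omega_\rho(\lambda(\varpi))|\leq1$ for every
$\lambda\in X_*(A_M)$ in the closed chamber of $P$.
\item Let $h\in\HH_\OO(M,K_M)$. Suppose that, for every $\Gamma$, the eigenvalues
of $T$ on $\iota(h)\VV_\Gamma^K$ are units. Then $\iota(h)$ is $\OO$-valued.
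\end{enumerate}
\end{lemma}

\begin{proof}
(1) For small $K$, the number $\omega_\rho(\lambda(\varpi))$ is an eigenvalue of
$t(\lambda(\varpi))$ on $\VV_\Gamma^K$. This operator preserves the $\OO$-valued
functions on the finite set $\Gamma\backslash G/K$.

(2) By Cayley--Hamilton, the inverse of $T$ on $\iota(h)\VV_\Gamma^K$ is $\Pi(T)$
for a polynomial $\Pi$ over $\OO$. Hence $\iota(h)$ acts on $\VV_\Gamma^K$ as
$\Pi(T)^nt(a^nh)$ for $n\gg0$, and so it preserves the $\OO$-valued functions. Now
apply \eqref{eq:lattice}.
\end{proof}

Call $m\in M$ \emph{contracting} if the eigenvalues of $\Ad(m)$ have valuation zero
on $\Lie M$ and positive valuation on $\Lie U$. This is an open condition, and it is
preserved by extension of $F$.

\begin{lemma}\label{lem:vanish}
Suppose that $P\neq G$.
\begin{enumerate}
\item The distribution $\mu$ vanishes on the set of contracting elements.
\item Suppose that $S$ is $\ZZ_{(\ell)}$-valued for every adapted $K$, and let
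$\chi$ be a smooth character of $M$ of order $\ell$. Then $\mu$ vanishes on the set
of compact elements $m$ with $\chi(m)\neq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the element $m$ is compact modulo the center of $M$. By the
Bruhat--Tits fixed point theorem, it moves some point $x$ of the building of $M$ by
a translation along $A_M$, which is trivial in case (2). All elements near $m$ do
the same with the same $x$. So it suffices to show that $\mu(me_{K_M})=0$ for
$K=G_{x,r}$.

(1) We have $m\in M^+$, and $m^n\in a^dM^+$ for large $n$. Hence
$t(m)-\iota(me_{K_M})=(1-\epsilon)t(m)$ is nilpotent. By \eqref{eq:lattice} we get
$\mu(me_{K_M})=\tau(t(m))$, which is zero because $m\notin K$.

(2) Here $m$ normalizes $K$ and commutes with $T$, hence with $\epsilon$. Since
$\chi$ is trivial on $K_M$, the finite cyclic group $C=\langle m\rangle K/K$ has
order divisible by $\ell$. For $\Gamma$ small enough, $C$ acts freely on
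$\Gamma\backslash G/K$. The image of $\epsilon$ on the $\ZZ_{(\ell)}$-valued
functions on this set is then a projective $\ZZ_{(\ell)}[C]$-module. The character
of such a module vanishes on elements of order divisible by $\ell$. Conclude by
\eqref{eq:mu}.
\end{proof}

Let $M_c$ be the set of elements of $M$ that are compact modulo the center. A
function $h\in C_c^\infty(M)$ is a \emph{cusp form} if $\int_Nh(gng')\,dn=0$ for all
$g,g'\in M$ and for the unipotent radical $N$ of every proper parabolic subgroup
of $M$.

\begin{lemma}\label{lem:selberg}
The set $M_c$ is open and closed. If $h$ is an $\OO$-valued cusp form, then
$h-h1_{M_c}$ is killed by every conjugation-invariant $\OO$-linear map from
$C_c^\infty(M,\OO)$ to an $\OO$-module.
\end{lemma}

\begin{proof}
Following Deligne \cite{De}, attach to $m\in M$ a parabolic subgroup $Q_m$ of $M$
and a Levi factor $L_m$. Their Lie algebras are the sums of the generalized
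eigenspaces of $\Ad(m)$ of valuation $\geq0$ and of valuation $0$, respectively. For
$Q=LN$, let $L^Q$ be the open set of those $l\in L$ with $(Q_l,L_l)=(Q,L)$. The map
\[M\times^LL^Q\longrightarrow M,\qquad(g,l)\longmapsto glg^{-1},\]
is injective. It is a local homeomorphism, because $1-\Ad(l)$ is invertible on
$\Lie M/\Lie L$. Its images $M^Q$ form a partition of $M$ into open sets, indexed by
the conjugacy classes of $Q$, and $M^M=M_c$.

Thus $C_c^\infty(M^Q,\OO)$ is compactly induced from the $L$-module
$C_c^\infty(L^Q,\OO)$. Since $M$ and $L$ are unimodular and $p\in\OO^\times$,
Shapiro's lemma identifies the $M$-coinvariants of the first module with the
$L$-coinvariants of the second. The class of $h1_{M^Q}$ corresponds to the integral,
over $gL\in M/L$, of the classes of the functions $l\mapsto h(glg^{-1})$. Integrate
first along the fibers of $M/L\to M/Q$. This gives the class of
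$l\mapsto\int_Nh(gnln^{-1}g^{-1})\,dn$. If $Q\neq M$ this function is zero, because
$n\mapsto l^{-1}nln^{-1}$ is a bijection of $N$ with constant Jacobian and $h$ is a
cusp form.
\end{proof}

\section{Stabilization on the integral side}\label{sec:integral}

\subsection{A polynomial in corank one}\label{sec:corank}
Let $P$ be a maximal proper parabolic subgroup. The group $N_G(M)/M$ has order at
most $2$. Its nontrivial element $w$, if there is one, sends $\lambda_P$ to
$-\lambda_P$. Let $\rho$ be an irreducible cuspidal representation of $M$, put
$\alpha=\omega_\rho(a)$, and assume that $\alpha^2\neq1$. By the geometric lemma
\cite{BZ}, for $Q,Q'\in\{P,\bar P\}$ we have
\begin{equation}\label{eq:geom}
r_Qi_{Q'}\rho\simeq\rho\oplus{}^w\rho ,
\end{equation}
where the second term is omitted if there is no $w$. The element $a$ acts on the two
terms by $\alpha$ and $\alpha^{-1}$. By Frobenius reciprocity, the endomorphisms of
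$i_P\rho$ and $i_{\bar P}\rho$ are scalars, and the projections on the
$\alpha$-eigenspace give the standard intertwining operators
\[J:i_{\bar P}\rho\to i_P\rho,\qquad J':i_P\rho\to i_{\bar P}\rho .\]
This construction commutes with restriction to the derived group of $G$, which
contains $a$, $U$ and $\bar U$.

For the rest of \S\ref{sec:corank} the group $G$ is semisimple. Then the center of
$M$ is compact modulo $a^\ZZ$. An element of $M_c$ is compact if it has degree zero,
and contracting if it has positive degree.

Fix an irreducible cuspidal representation $\sigma$ of $M$ with $|\omega_\sigma|=1$.
Its unramified twists are the representations $\sigma_X=\sigma\otimes X^{\deg}$,
$X\in\CC^\times$. We write $\alpha=\omega_\sigma(a)X^{\deg a}$. The absolute value
of a matrix coefficient of $\sigma$ takes finitely many values. So, after
translating and scaling, we can choose a coefficient
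\[f(m)=\langle\sigma(m^{-1})v_0,v_0^\vee\rangle\]
that is $\OO$-valued and satisfies $f(1)=1$. Choose an adapted $K$ such that $f$ is
$K_M$-biinvariant. Let $f_i$ be the restriction of $f$ to the elements of degree
$i$, extended by zero. Each $f_i$ is a cusp form and lies in the Bernstein component
of $\sigma$. Lemmas \ref{lem:selberg} and \ref{lem:vanish}(1) give
\begin{equation}\label{eq:positive}
\mu(f_i)=0\qquad(i>0).
\end{equation}
Finally, put
\[y_d=T^{*d}(T^*-T),\qquad \Delta_d=(y_d-Ty_dT)\,T^{d+1}.\]

\begin{proposition}\label{prop:c}
There is a polynomial $c=\sum_{i\geq0}c_iX^i\in\OO[X]$ with the following
properties.
\begin{enumerate}
\item If $0<|X|<1$ and $c(X)\neq0$, then $J:i_{\bar P}\sigma_X\to i_P\sigma_X$ is
bijective.
\item For $d$ and $n$ large, $t(a^nf_0)\,\Delta_d=t\bigl(a^n\sum_ic_if_i\bigr)$.
\item We have $c_0\,\mu(f_0)=1$.
\item If $T$ has a Drazin inverse in $\HH_k(G,K)$, then $\sum_ic_i\,\mu_k(f_i)=1$ in
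$k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $d$ large enough that \eqref{eq:drazin} holds for both $T$ and $T^*$ over
$\CC$.

\smallskip
\emph{Definition of $c$.} Assume that $\alpha^2\neq1$ and put
$V=i_{\bar P}\sigma_X$. For $v\in\sigma^{K_M}$, let $\phi_v\in V^K$ be the function
supported on $\bar PK$ with $\phi_v(1)=v$. Define $\phi'_v\in(i_P\sigma_X)^K$ in the
same way. A direct computation gives $T\phi_v=\alpha\phi_v$ and
$T^*\phi'_v=\alpha^{-1}\phi'_v$. Scale $J$ and $J'$ so that
$(J\phi_v)(1)=(J'\phi'_v)(1)=v$. Then $JJ'$ and $J'J$ are equal to the same scalar
$j(X)$. We set
\[c(X)=(1-\alpha^2)^2j(X),\]
which makes (1) clear.

By Theorem \ref{thm:bern} and \eqref{eq:geom}, the nonzero eigenvalues of $T$ and
$T^*$ on $V^K$ are semisimple and belong to $\{\alpha,\alpha^{-1}\}$. Let $E$ be the
spectral projector of $T$ for $\alpha$, and $E^*$ that of $T^*$ for $\alpha^{-1}$.
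The maps $u\mapsto(Ju)(1)$ and $u\mapsto u(1)$ factor through $E$ and $E^*$
respectively, and identify their images with $\sigma^{K_M}$. Hence
$Eu=\phi_{(Ju)(1)}$ and $E^*\phi_v=J'\phi'_v$. We obtain
\begin{equation}\label{eq:E}
\begin{gathered}
EE^*E=j(X)E,\\
T^d(T-\alpha^{-1})=\alpha^d(\alpha-\alpha^{-1})E,\qquad
T^{*d}(T^*-\alpha)=\alpha^{-d}(\alpha^{-1}-\alpha)E^*.
\end{gathered}
\end{equation}
So $T^d(T-\alpha^{-1})T^{*d}(T^*-\alpha)$ multiplies $\phi_v$ by
$-\alpha^{-2}c(X)$. As $X$ varies, the spaces $V^K$ are identified with a fixed
space on which each element of $\HH(G,K)$ acts by a matrix of Laurent polynomials in
$X$. It follows that $c=\sum_{i\in\ZZ}c_iX^i$ is a Laurent polynomial.

The value $c(X)$ depends only on the isomorphism class of $\sigma_X$. So, whenever
$c_i\ne0$, the function $\sigma_X\mapsto X^i$ defines an element $z_i$ of the
Bernstein center of $M$. Twisting by unramified characters shows that the
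distribution $z_i$ is supported in degree $i$. Since $z_i*f=f$, we get
$z_i*f_b=f_{b+i}$ for every $b\in\ZZ$. Therefore
\[g_b=\sum_ic_if_{b+i}\]
acts on $\sigma_X$ as $c(X)f_b$ does.

\smallskip
\emph{An identity in $\HH(G,K)$.} We claim that
\begin{equation}\label{eq:key}
\iota(f_b)\,\Delta_d=\iota(g_b).
\end{equation}
Both sides kill every irreducible $\pi$ such that no $\sigma_X$ occurs in $r_P\pi$.
Every other irreducible representation is a subquotient of some
$V=i_{\bar P}\sigma_X$. By polynomial dependence, it suffices to check
\eqref{eq:key} on $V$ for the infinitely many $X$ such that $\sigma_X$ is unitary
and $\alpha^2\neq1$. Then $V$ is unitary with scalar commutant, hence irreducible.

On $V^K$ write $\epsilon=E+E'$, where $E'$ is the projector of $T$ for
$\alpha^{-1}$. Both sides of \eqref{eq:key} lie in $\epsilon\HH(G,K)\epsilon$, and
every $\iota(h)$ commutes with $E$ and $E'$. We compare the four blocks. The
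off-diagonal blocks of $y_d-Ty_dT$ vanish, because $\alpha\alpha^{-1}=1$. By
\eqref{eq:E},
\[E\Delta_dE=(1-\alpha^2)\alpha^{d+1}\,E\,T^{*d}(T^*-\alpha)\,E
=(1-\alpha^2)^2j(X)E=c(X)E ,\]
so the two sides have the same $E$-block. If ${}^w\sigma_X$ is absent or is not an
unramified twist of $\sigma$, both $E'$-blocks vanish. Otherwise
${}^w\sigma_X\simeq\sigma_{X'}$ and $V\simeq i_{\bar P}\sigma_{X'}$. The $E'$-block
for $X$ is then the $E$-block for $X'$, which we have just treated. This proves
\eqref{eq:key}.

Multiplying \eqref{eq:key} on the left by a large power of $T$ gives
\begin{equation}\label{eq:keyt}
t(a^nf_b)\,\Delta_d=t(a^ng_b),
\end{equation}
which contains (2). The left side is $\OO$-valued, so $g_b$ is too. Hence
$c_i=g_{-i}(1)\in\OO$ for all $i$.

\smallskip
\emph{Taking traces.} We work over $\CC$, or over $k$ under the hypothesis of (4),
and drop the subscript $k$. In both cases, multiplying \eqref{eq:keyt} by $S^n$
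gives back \eqref{eq:key}. Put $h=a^{d+1}(1-a^2)f_b$, and take $d$ so large that
$\iota(h)=t(h)$. Since $\tau$ is a trace and $T$ commutes with $\iota(f_b)$, formula
\eqref{eq:orth} gives
\[\mu(g_b)=\tau\bigl(t(h)y_d\bigr)
=\tau\bigl(t(h)T^{*(d+1)}\bigr)-\tau\bigl(t(ah)T^{*d}\bigr)
=\bigl((1-a^2)^2f_b\bigr)(1).\]
Comparing degrees, we find
\begin{equation}\label{eq:plancherel}
\sum_ic_i\,\mu(f_{b+i})=
\begin{cases}1&\text{if }b=0,\\0&\text{if }b>0.\end{cases}
\end{equation}
The case $b=0$ over $k$ is (4).

It remains to prove (3) and to show that $c$ has no negative powers of $X$. Over
$\CC$ we have $\mu(f_0)\neq0$. Indeed $\iota(f_0)\neq0$, so by \eqref{eq:lattice}
some $\sigma_X$ occurs in $r_P\VV_\Gamma$ when $\Gamma$ is small enough. By
\eqref{eq:mu}, $\mu(f_0)$ is then a positive multiple of $\tr\sigma(f_0)$. By Schur
orthogonality this trace is a nonzero multiple of $f(1)$. Now suppose that the
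lowest term of $c$ were $c_{-b}X^{-b}$ with $b>0$. Then \eqref{eq:plancherel} and
\eqref{eq:positive} would give $c_{-b}\,\mu(f_0)=0$, which is impossible. So
$c\in\OO[X]$, and the case $b=0$ gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}\label{sec:steps}
We first recall the Brauer homomorphism of \cite{TV}.

\begin{lemma}\label{lem:brauer}
Let $\theta$ be an automorphism of order $\ell$ of a locally profinite group
$\tilde G$, and let $\tilde K$ be a $\theta$-stable open pro-$p$ subgroup. Let $G$
and $K$ be the groups of fixed points, and give $\tilde K$ and $K$ volume $1$.
Restriction of functions induces a ring homomorphism
\[\Br:\HH_\OO(\tilde G,\tilde K)^\theta\longrightarrow\HH_k(G,K).\]
For $g\in G$ we have $\tilde Kg\tilde K\cap G=KgK$ and
$[\tilde Kg\tilde K:\tilde K]\equiv[KgK:K]\pmod\ell$. In particular
$\Br(e_{\tilde K}ge_{\tilde K})=e_Kge_K$.
\end{lemma}

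\begin{proof}
A $\theta$-stable coset of a $\theta$-stable pro-$p$ subgroup contains a fixed
point, since it is an inverse limit of finite $\theta$-sets of cardinality prime to
$\ell$. So the fixed points of $\tilde G/\tilde K$ form $G/K$, and those of
$\tilde Kg\tilde K/\tilde K\simeq\tilde K/(\tilde K\cap g\tilde Kg^{-1})$ form
$KgK/K$. All other orbits of $\theta$ have $\ell$ elements. Modulo $\ell$ they
contribute neither to the index nor to the sum over $\tilde G/\tilde K$ that
computes a convolution at a point of $G$.
\end{proof}

Fix an integer $D\geq1$ and consider the following two statements.
\begin{itemize}
\item[$\mathrm S(F,\ell)$:] For every reductive group of dimension at most $D$ over
$F$, every $P$ and every adapted $K$, the element $S$ is $\ZZ_{(\ell)}$-valued.
\item[$\mathrm U(F,\ell)$:] For every semisimple group of dimension at most $D$ over
$F$, and all $P$, $\sigma$, $f$, $K$ as in \S\ref{sec:corank}, the number $c_0$ is a
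unit.
\end{itemize}
We have to prove $\mathrm S(F,\ell)$ for all $F$ and all $\ell\neq p$.

\medskip
\emph{Step 1: $\mathrm U(F,\ell)$ implies $\mathrm S(F,\ell)$.}
A polynomial over $\OO$ with unit constant term has no zero with $|X|<1$. So
$\mathrm U(F,\ell)$ and Proposition \ref{prop:c}(1) show that
\begin{equation}\label{eq:iso}
i_{\bar P}\rho\simeq i_P\rho\quad
\text{if $P$ is maximal, $\rho$ is irreducible cuspidal, and $|\omega_\rho(a_P)|<1$.}
\end{equation}
This holds first for semisimple groups. It extends to reductive groups of dimension
at most $D$, because the bijectivity of $J$ can be tested on the derived group,
where $\rho$ becomes a finite sum of irreducible cuspidal representations.

Let $\pi\subset\VV_\Gamma$ be irreducible. Choose an embedding $\pi\subset i_Q\rho$,
with $\rho$ an irreducible cuspidal representation of a Levi factor $L$ of $Q$. We
claim that $|\omega_\rho|=1$. Give $X_*(A_L)\otimes\mathbb R$ the restriction of a
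Weyl-invariant inner product, and define $\nu$ in this space by
$(\nu,\lambda)=\log|\omega_\rho(\lambda(\varpi))|$.

Suppose that a wall of the chamber of $Q$ strictly separates this chamber from
$\nu$. Let $Q'$ be the parabolic subgroup on the other side, and let $L_1\supset L$
be the Levi subgroup attached to the wall. Then $Q\cap L_1$ and $Q'\cap L_1$ are
opposite maximal parabolic subgroups of $L_1$. The cocharacter
$\lambda_{Q\cap L_1}$ is orthogonal to the wall and points to the side of $Q$, so
$|\omega_\rho(a_{Q\cap L_1})|<1$. By \eqref{eq:iso} for $L_1$ and induction in
stages, $i_Q\rho\simeq i_{Q'}\rho$. Replacing $Q$ by $Q'$ lowers the number of root
hyperplanes that strictly separate the chamber from $\nu$.

We may therefore assume that $\nu$ lies in the closed chamber of $Q$. Since $\rho$
is a quotient of $r_Q\pi$, Lemma \ref{lem:lattice}(1) gives $(\nu,\nu)\leq0$. Hence
$\nu=0$, which proves the claim.

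Now let $P$ be any parabolic subgroup. By Theorem \ref{thm:bern}, each nonzero
eigenvalue of $T$ on $\pi^K$ is the value at $a$ of the central character of a
conjugate of $\rho$. So it is a unit. Lemma \ref{lem:lattice}(2), applied to
$h=a^{-1}e_{K_M}$, shows that $S=\iota(h)$ is $\OO$-valued.

\medskip
\emph{Step 2: $\mathrm U(F,\ell)$ holds if $\ell$ divides $q-1$ and $\ell>3D^2$.}
Let $\zeta\in F$ be a primitive $\ell$-th root of unity and put
$s=\lambda_P(\zeta)$. The weights of $\lambda_P$ on $\Lie U$ lie between $1$ and
$\ell-1$, so the connected centralizer of $s$ is $M$. As $wsw^{-1}=s^{-1}\neq s$,
the centralizer of $s$ in $G$ is exactly $M$. The element $s$ normalizes $K$, and
Lemma \ref{lem:brauer} applies to conjugation by $s$. Since $\delta_P(a)^{1/2}$ is a
power of $q$, and $q=1$ in $k$, we get
\[\Br(t(h))=\delta_P^{-1/2}h,\qquad\Br(T)=a,\qquad\Br(T^*)=a^{-1},\qquad
\Br(\Delta_d)=(1-a^2)^2 .\]
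Apply $\Br$ to Proposition \ref{prop:c}(2) and evaluate both sides at $a^n$. The
result is $1=c_0$ in $k$.

\medskip
\emph{Step 3: if $q-1$ has a prime factor $\ell'>3D^2$, then $\mathrm U(F,\ell)$
holds for every $\ell\neq p$.}
By Steps 1 and 2 we know $\mathrm S(F,\ell')$. Choose a character $\chi_0$ of
$F^\times$ of order $\ell'$, and an element $u$ of valuation zero with
$\chi_0(u)\neq1$. Put
\[\chi(m)=\chi_0\bigl(\det(\Ad(m)|\Lie U)\bigr),\qquad s=\lambda_P(u).\]
The sum of the weights of $\lambda_P$ on $\Lie U$ is positive and less than $\ell'$,
so $\chi(s)$ has order $\ell'$. Replacing $\chi$ by the trivial character if
necessary, we may assume that $\omega_{\sigma\chi}(s)^2\neq1$. Since $s$ is compact
and $w$ inverts it, ${}^w(\sigma\chi)$ is then not an unramified twist of
$\sigma\chi$.

Put $h=\chi^{-1}f_0$. It is $\OO$-valued and lies in the Bernstein component of
$\sigma\chi$. The cusp form $f_0-h$ is supported in degree zero and vanishes where
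$\chi=1$. So Lemma \ref{lem:selberg}, and Lemma \ref{lem:vanish}(2) for the prime
$\ell'$, give the equality of complex numbers
\[\mu(f_0)=\mu(h).\]

We now show that $\iota(h)$ is $\OO$-valued. An eigenvalue of $T$ on
$\iota(h)\VV_\Gamma^K$ has the form $\omega_\rho(a)$, where $\rho$ is an unramified
twist of $\sigma\chi$ that occurs in $r_P\pi$ for some irreducible
$\pi\subset\VV_\Gamma$. As $\pi$ is unitary, the Hermitian dual of $\rho$ is $\rho$
or ${}^w\rho$. It is also an unramified twist of $\rho$, so it is $\rho$, and $\rho$
is unitary. Then $i_P\rho$ and $i_{\bar P}\rho$ are unitary. They have scalar
commutant by the geometric lemma, because ${}^w\rho\not\simeq\rho$. So both are
irreducible and isomorphic to $\pi$, and $\rho$ also occurs in $r_{\bar P}\pi$.
Lemma \ref{lem:lattice}(1) for $P$ and $\bar P$ gives $|\omega_\rho(a)|=1$. By Lemma
\ref{lem:lattice}(2), $\iota(h)$ is $\OO$-valued.

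Hence $\mu(f_0)=\tau(\iota(h))\in\OO$, and $c_0$ is a unit by Proposition
\ref{prop:c}(3).

\medskip
\emph{Step 4: if $\tilde F/F$ is unramified of degree $\ell$, then
$\mathrm S(\tilde F,\ell)$ implies $\mathrm U(F,\ell)$.}
Let $\theta$ generate the Galois group, and mark objects over $\tilde F$ with a
tilde. For $K=G_{x,r}$ take $\tilde K=\tilde G_{x,r}$, so that $\tilde K^\theta=K$.
The element $a$ and the function $\deg$ on $M$ are the same over both fields. To
normalize over $\tilde F$, use a square root of $q^\ell$ that is equal to $\sqrt q$
in $k$. This is harmless, as a change of square root only multiplies $\tilde\mu$ by
$(-1)^{\deg}$.

By hypothesis $\tilde S$ is $\OO$-valued, and by uniqueness it is
$\theta$-invariant. Since $\Br(\tilde T)=T$, the element $\Br(\tilde S)$ is a Drazin
inverse of $T$ in $\HH_k(G,K)$. So $\mu_k$ is defined. Every $h\in\HH_\OO(M,K_M)$
has a $\theta$-invariant extension $\tilde h$ to $\tilde M$, obtained by replacing
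each $1_{K_MmK_M}$ with $1_{\tilde K_Mm\tilde K_M}$. Lemma \ref{lem:brauer} gives
$\Br(\tilde t(a^n\tilde h))=t(a^nh)$ for large $n$. Hence, by \eqref{eq:iota},
\begin{equation}\label{eq:descent}
\mu_k(h)=\tilde\mu(\tilde h)\quad\text{in }k .
\end{equation}

The distribution $\tilde\mu$ is $\theta$-invariant, and by
$\mathrm S(\tilde F,\ell)$ it sends $C_c^\infty(\tilde M,\OO)$ to $\OO$. A
$\theta$-invariant function in $C_c^\infty(\tilde M,\OO)$ that vanishes on $M$ has
the form $\sum_{i=0}^{\ell-1}\theta^ih'$, because $\theta$ acts freely on its
support. So $\tilde\mu$ sends it into $\ell\OO$. It follows that the right side of
\eqref{eq:descent} is the same for all $\theta$-invariant $\OO$-valued extensions of
$h$. Thus it defines a conjugation-invariant map $C_c^\infty(M,\OO)\to k$ that
extends $\mu_k$.

This map kills every $h$ supported on contracting elements. Indeed, such an $h$ has
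an extension supported on contracting elements of $\tilde M$, and Lemma
\ref{lem:vanish}(1) applies to $\tilde\mu$. Lemma \ref{lem:selberg} now gives
$\mu_k(f_i)=0$ for $i>0$. So Proposition \ref{prop:c}(4) reads $c_0\,\mu_k(f_0)=1$,
and $c_0$ is a unit.

\medskip
\emph{Step 5: conclusion.}
Let $F_n/F$ be the unramified extension of degree $\ell^n$, and choose $n$ with
$\ell^n>\max(6,3D^2)$. By Zsigmondy's theorem \cite{Zs}, there is a prime $\ell'$
modulo which $q$ has order exactly $\ell^n$. Then $\ell'$ divides $q^{\ell^n}-1$,
and $\ell'>\ell^n>3D^2$. Steps 3 and 1 give $\mathrm S(F_n,\ell)$. Steps 4 and 1
show that $\mathrm S(F_{i+1},\ell)$ implies $\mathrm S(F_i,\ell)$. So
$\mathrm S(F,\ell)$ holds. \qed

\section{Finiteness over the center}\label{sec:center}

\subsection{Integral central elements}
Put $R_0=\Zp[\sqrt q]$. Fix a minimal parabolic subgroup $P_0$ and a maximal split
torus $A_0\subset P_0$, with Weyl group $W$ and cocharacter lattice $Y_0$. We give
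$Y_0\otimes\QQ$ a $W$-invariant inner product and write $[\lambda]$ for the image of
$\lambda$ in a group ring.

Let $K_0$ be the stabilizer of a special point $x$ of the extended apartment of
$A_0$. A group $K=G_{x,r}$ is normal in $K_0$ and adapted to every standard Levi
subgroup. We write $\iota_P$ and $\epsilon_P$ for the objects attached to a standard
parabolic subgroup $P$. By Theorem \ref{thm:stab}, $\iota_P$ sends
$\HH_{R_0}(M,K_M)$ into $\HH_{R_0}(G,K)$.

For dominant $\lambda\in Y_0$ put
$T_\lambda=\delta_{P_0}(\lambda(\varpi))^{-1/2}e_K\lambda(\varpi)e_K$, so that
$T_\lambda T_{\lambda'}=T_{\lambda+\lambda'}$. Let $Y\subset Y_0$ have finite index.
By the Cartan decomposition and Gordan's lemma, there are finitely many elements
$m_i$ of the minimal Levi subgroup, lying in the monoid $M^+$ attached to $P_0$,
such that $G$ is the union of the sets $K_0m_i\lambda(\varpi)K_0$ with
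$\lambda\in Y$ dominant. For $g=\kappa m_i\lambda(\varpi)\kappa'$ in such a set,
\begin{equation}\label{eq:cartan}
e_Kge_K\in R_0^\times\cdot(e_K\kappa m_ie_K)\,T_\lambda\,(e_K\kappa'),
\end{equation}
and the two outer factors range over a finite set.

We now define the central elements. For a Levi subgroup $L\supset A_0$, averaging
over its Weyl group gives the orthogonal projection $\pr_L:|W|Y_0\to X_*(A_L)$. An
irreducible cuspidal representation $\rho$ of $L$ thus defines a character
\[\nu_\rho:|W|Y_0\to\CC^\times,\qquad
\lambda\mapsto\omega_\rho\bigl(\pr_L(\lambda)(\varpi)\bigr).\]
Its $W$-orbit depends only on the conjugacy class of $(L,\rho)$. For
$\varphi\in\CC[|W|Y_0]^W$, the function $(L,\rho)\mapsto\varphi(\nu_\rho)$ is
regular on the variety of cuspidal supports. It defines an element $z_\varphi$ of
the Bernstein center, and $\varphi\mapsto z_\varphi$ is a ring homomorphism. If
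$\lambda$ is central, then $z_{[\lambda]}$ is the central element
$\lambda(\varpi)$. The same formula defines $z^M_\varphi$ for a standard Levi
subgroup $M$, and compatibility with Jacquet functors gives
\begin{equation}\label{eq:HC}
z_\varphi\,\epsilon_P=\iota_P(z_\varphi^Me_{K_M}).
\end{equation}

\begin{proposition}\label{prop:central}
For every open pro-$p$ subgroup $K$, there is a $W$-stable subgroup
$Y\subset|W|Y_0$ of finite index such that $z_\varphi e_K$ is $R_0$-valued for all
$\varphi\in R_0[Y]^W$.
\end{proposition}

\begin{proof}
We may shrink $K$, so we take $K=G_{x,r}$. We argue by induction on the semisimple
rank. Choose a $W$-stable lattice $Y'\oplus Y''\subset|W|Y_0$ of finite index, with
$Y'\subset X_*(A_G)$ and $Y''$ orthogonal to $X_*(A_G)$. Take it inside the lattices
provided by induction for all proper standard Levi subgroups. We have
$R_0[Y'\oplus Y'']^W=R_0[Y']\otimes B$, where $B=R_0[Y'']^W$. The first factor acts
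by elements of the group, so only $B$ matters. Let
\[B_0=\{\varphi\in B: z_\varphi e_K\text{ is $R_0$-valued}\}.\]
This is an $R_0$-subalgebra of $B$. We first show that it has finite index.

Let $I\subset\HH_{R_0}(G,K)$ be the two-sided ideal generated by the $\epsilon_P$
with $P$ standard and proper. By \eqref{eq:HC} and the choice of the lattice,
\begin{equation}\label{eq:I}
z_\varphi I\subset I\qquad(\varphi\in B).
\end{equation}

\emph{Only finitely many values matter.} Let $G^0$ be the intersection of the
kernels of the unramified characters of $G$. For $\varphi\in B$, twisting by these
characters does not change $z_\varphi$, so $z_\varphi$ is supported on $G^0$. If
$g\in G^0$ lies outside a large compact set, then some simple root takes a large
value on the cocharacter $\lambda$ in \eqref{eq:cartan}. For the corresponding
maximal parabolic subgroup $P$, the cocharacter $\lambda-2d\lambda_P$ is then
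dominant. So $T_\lambda$ is a multiple of $T^d=\epsilon_PT^d$, and $e_Kge_K\in I$.
By \eqref{eq:I},
\[(z_\varphi e_K)(g^{-1})=\tau(z_\varphi\,e_Kge_K)\in R_0 .\]
Thus $z_\varphi e_K$ is $R_0$-valued outside a finite set $\Omega$ of double cosets
that does not depend on $\varphi$.

\emph{The denominators are bounded.} Let $e\in\HH(G,K)$ be the central idempotent of
the non-cuspidal Bernstein components. It satisfies $eI=I$. Let $\pi$ be irreducible
and non-cuspidal with $\pi^K\neq0$, and embed it in some $i_P\rho$ with $P$ standard
and proper and $\rho$ irreducible. Since $G=PK_0$ and $K$ is normal in $K_0$, we
have $\rho^{K_M}\neq0$, and so $\epsilon_P\pi^K\neq0$. Hence the idempotent $e$
kills every simple module of $\HH(G,K)/(I\otimes_{R_0}\CC)$, and must lie in
$I\otimes_{R_0}\CC$. Being the unit element of that ring, it is defined over the
fraction field of $R_0$. So $Ne\in I$ for some integer $N\geq1$. On cuspidal
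representations, $z_\varphi$ acts by the value $\varphi(1)\in R_0$ of $\varphi$ at
the trivial character. Therefore
\[N(z_\varphi-\varphi(1))e_K=(z_\varphi-\varphi(1))Ne\in I .\]

These two facts show that $B/B_0$ embeds in the finite group
$(N^{-1}R_0/R_0)^\Omega$.

\emph{Passing to a sublattice.} The kernel $\mathfrak c$ of the action of $B_0$ on
$B/B_0$ is an ideal of $B$ of finite index, contained in $B_0$. The ring $B$ is
noetherian and $R_0[Y'']$ is finite over it. By the Artin--Rees lemma,
$\mathfrak c^nR_0[Y'']\cap B\subset\mathfrak c$ for some $n$. The ring
$R_0[Y'']/\mathfrak c^nR_0[Y'']$ is finite, so there is $m\geq1$ such that
$[m\lambda]=1$ in it for all $\lambda\in Y''$. For $\varphi\in R_0[mY'']^W$ we get
$\varphi-\varphi(1)\in\mathfrak c$, and hence $\varphi\in B_0$. So
$Y=Y'\oplus mY''$ works.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:end}

\emph{Step 1: $F$ has characteristic zero, $H=K=G_{x,r}$ and $R=\Zp$.}
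Take $Y$ as in Proposition \ref{prop:central}. Then $\HH_{R_0}(G,K)$ is an algebra
over the finitely generated ring $C=R_0[Y]^W$. Let $\lambda\in Y$ be dominant, and
let $P=MU$ be the standard parabolic subgroup whose Levi factor is the centralizer
of $\lambda$. We have $\epsilon_PT_\lambda=\iota_P(z^M_{[\lambda]}e_{K_M})$. The
monic polynomial
\[\Pi(X)=\prod_{w\in W}\bigl(X-[w\lambda]\bigr)\in C[X]\]
vanishes at $[\lambda]$, so $\epsilon_P\Pi(T_\lambda)=0$ by \eqref{eq:HC}. For large
$n$ we have $\lambda(\varpi)^n\in a^dM^+$, whence
$T_\lambda^n=T_\lambda^n\epsilon_P$. So $T_\lambda^n\,\Pi(T_\lambda)=0$, and
$T_\lambda$ is integral over $C$.

The dominant elements of $Y$ form a finitely generated monoid. So the commuting
elements $T_\lambda$ span a finite $C$-module, and by \eqref{eq:cartan} the algebra
$\HH_{R_0}(G,K)$ is finite over $C$.

Let $Z$ be the center of $\Zp[K\backslash G/K]$. As $R_0$ is finite free over $\Zp$,
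the center of $\HH_{R_0}(G,K)$ is $Z\otimes R_0$. This ring is finite over $C$,
hence of finite type, and it is finite over $Z$. By the Artin--Tate lemma, $Z$ is of
finite type. Finally $\Zp[K\backslash G/K]$ is a submodule of the finite $Z$-module
$\HH_{R_0}(G,K)$, so it is finite over $Z$.

\medskip
\emph{Step 2: change of $H$ and $R$.}
Let $F$ be arbitrary. Suppose that the theorem holds over $\Zp$ for an open pro-$p$
subgroup $K\subset H$, and let $Z$ be the center of $\Zp[K\backslash G/K]$. The
$H$-biinvariant functions form a $Z$-submodule of this algebra, since $z*h=h*z$ is
invariant on both sides when $h$ is. The product of $\Zp[H\backslash G/H]$ is
$[H:K]^{-1}$ times convolution, so it is $Z$-bilinear. Thus $\Zp[H\backslash G/H]$
is a finite $Z$-algebra, and $R[H\backslash G/H]$ is a finite algebra over the
noetherian ring $R\otimes Z$. Its center is a finite $R\otimes Z$-module, hence an
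$R$-algebra of finite type. Together with Step 1, this proves the theorem in
characteristic zero.

\medskip
\emph{Step 3: $F$ has characteristic $p$.}
We use the main theorem of Ganapathy \cite{Gan}, which extends a theorem of Kazhdan
to all connected reductive groups. It concerns the congruence subgroups $K_m$ of a
special parahoric subgroup, which are pro-$p$ and form a basis of neighborhoods
of $1$. For each $m$ it provides a connected reductive group $G'$ over a
sufficiently close local field of characteristic zero, a compact open subgroup
$K'_m$, and a bijection
\[K_m\backslash G/K_m\simeq K'_m\backslash G'/K'_m\]
that induces an isomorphism of complex Hecke algebras. The structure constants are
then the same, so $\Zp[K_m\backslash G/K_m]\simeq\Zp[K'_m\backslash G'/K'_m]$. The
theorem therefore holds for $K_m$ over $\Zp$, and Step 2 gives the general case.
\qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
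The category of smooth $\Zp G$-modules is a product of subcategories indexed by
depth, each of which has a finitely generated projective generator
\cite[Appendix]{Dat09}. The module $V$ lies in a product $\mathcal C$ of finitely
many of them. Let $Z$ be the center of $\mathcal C$. For every sufficiently small
open pro-$p$ subgroup $K$, the component of $\Zp[G/K]$ in $\mathcal C$ is a
projective generator. So $Z$ is the center of the corresponding direct factor of
$\Zp[K\backslash G/K]$. By Theorem \ref{thm:main}, $Z$ is of finite type and $V^K$
is a finite $R\otimes Z$-module. The submodules $V^H\subset V^K$, for $H\supset K$,
are then finite over $R\otimes Z$. So is
$\mathfrak Z_V\subset\End_{R\otimes Z}(V^K)$. Since $R\otimes Z$ acts on $V$ through
$\mathfrak Z_V$, both assertions follow.
\end{proof}

\end{document}
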